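\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\newtheorem{eje}[teo]{Example}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\spn}{sp}
\DeclareMathOperator{\vol}{vol}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\HH{{\mathsf H}}
\def\e{{\mathbf e}}

\title[Birkhoff averages for $\times a,\times b$]{Multifractal analysis of Birkhoff averages for $\times a,\times b$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the multifractal spectra of Birkhoff averages for the action on the circle of a semigroup generated by two or more pairwise coprime integers, such as $\{2^i3^j\}$. In contrast with the case of one expanding map, the points whose averages converge to a value other than the Lebesgue integral form a set of packing dimension zero. We compute the Hausdorff dimension of every level set of the upper limit and of the lower limit. Up to an affine change of variable, the answers depend only on the number of generators. We also prove that almost every orbit is uniformly distributed, with respect to any exact dimensional measure of positive dimension, invariant or not. These results follow from a structure theorem which holds for every orbit.
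\end{abstract}

\maketitle

\section{Introduction}
For a single expanding map, the size of the set of points with a given Birkhoff average is read off from the invariant measures, of which there are many. This paper studies the same problem for several commuting expanding maps. Here measure rigidity leaves only one ergodic measure of positive entropy, so the thermodynamic formalism has nothing to work with. The level sets can nevertheless be measured exactly.

To state the results, let $\T=\R/\Z$, identified with $[0,1)$, and let $\lambda$ be the Lebesgue measure. Throughout, $q_1,\dots,q_r\geq2$ are pairwise coprime integers and $r\geq 2$.

\begin{defi}
The \emph{Hardy--Littlewood--P\'olya sequence} $s_1<s_2<\cdots$ is the increasing enumeration of the semigroup $\Sigma=\{q_1^{i_1}\cdots q_r^{i_r}: i_1,\dots,i_r\geq0\}$. The \emph{Birkhoff averages} of a continuous function $\phi:\T\to\R$ are
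\[A_N\phi(x):=\frac1N\sum_{n=1}^N\phi(s_nx).\]
\end{defi}

\begin{eje}
For $(q_1,q_2)=(2,3)$ this is Furstenberg's $\times2,\times3$ action. If the $q_i$ are the first $r$ primes, then $\Sigma$ is the set of $q_r$-smooth numbers.
\end{eje}

Let $\mathcal M$ be the set of $\Sigma$-invariant probability measures, and put
\[\alpha_m=\min_{\mu\in\mathcal M}\int\phi\,d\mu,\qquad \alpha_0=\int\phi\,d\lambda,\qquad \alpha_M=\max_{\mu\in\mathcal M}\int\phi\,d\mu.\]
All limit points of $A_N\phi(x)$ lie in $[\alpha_m,\alpha_M]$. We consider the level sets
\[\overline J(\alpha):=\Big\{x:\limsup_{N\to\infty}A_N\phi(x)=\alpha\Big\},\qquad
\underline J(\alpha):=\Big\{x:\liminf_{N\to\infty}A_N\phi(x)=\alpha\Big\},\]
and $J(\alpha):=\overline J(\alpha)\cap\underline J(\alpha)$. The Hausdorff dimensions of these three sets, as functions of $\alpha$, are the \emph{upper spectrum}, the \emph{lower spectrum} and the \emph{Birkhoff spectrum}.

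For one map the Birkhoff spectrum was described by Pesin and Weiss \cite{pw}, Fan, Feng and Wu \cite{ffw}, and Barreira and Saussol \cite{bs}. Iommi and Jordan \cite{ij} treated maps with countably many branches, such as the Gauss map (see also \cite{fjlr}). They showed that $\dim_HJ(\alpha)$ is the supremum of the ratio of entropy to Lyapunov exponent, over the invariant measures with $\int\phi\,d\mu=\alpha$.

Much less is known for $\Sigma$. The set $J(\alpha_0)$ has full Lebesgue measure, and there is a fine metric theory \cite{ma,ph}. Furstenberg \cite{fu} proved that every irrational orbit is dense and observed that it need not be uniformly distributed. Fan, Queff\'elec and Queff\'elec \cite{fqq} showed that the exceptional points have positive dimension. Working with averages over squares of exponents, Usuki \cite{us} proved that the irregular set has dimension one, and that outside a set of dimension zero every orbit has a uniformly distributed portion. The latter result rests on the theorem of Rudolph \cite{ru} and Johnson \cite{jo}. So does the expectation that entropy should force uniform distribution. However, a lower bound on entropy shows directly only that a limit measure dominates some multiple of $\lambda$. This is also the form of the conclusions of Bourgain, Lindenstrauss, Michel and Venkatesh \cite{blmv} and of Burton and Juschenko \cite{bj}. Such results leave open, for instance, whether a set of positive dimension can be generic for $\frac12\lambda+\frac12\delta_0$.

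Our main result gives all three spectra. For $\xi,y>0$ and $0<d<1$ let
\begin{gather*}
g(\xi)=\frac{\xi^r}{(1+\xi)^r-1},\qquad R(d)=\max_{\xi>0}\frac{(1-d)^r\,g(\xi)}{(1+d\xi)^r},\\
\Phi(y)=\big(1+y^{-1/(r-1)}\big)^{1-r},\qquad \Psi=\Phi\circ R.
\end{gather*}
The function $R$ decreases continuously and strictly from $1$ to $0$. Thus $\Psi$ is a decreasing homeomorphism from $(0,1)$ onto $(0,2^{1-r})$.

\begin{teo}\label{main}
Let $\phi:\T\to\R$ be continuous.
\begin{enumerate}
\item If $\alpha\neq\alpha_0$, then $J(\alpha)$ has packing dimension zero. So does the union of these sets over all $\phi$ and all $\alpha\ne\int\phi\,d\lambda$.
\end{enumerate}
Assume now that $\alpha_M>\alpha_0$, and let $\alpha=\alpha_0+\beta(\alpha_M-\alpha_0)$ with $0<\beta\leq1$.
\begin{enumerate}
\setcounter{enumi}{1}
\item $\dim_H\overline J(\alpha)=1-\beta^{1/r}$.
\item $\dim_H\underline J(\alpha)=\Psi^{-1}(\beta)$ if $\beta<2^{1-r}$, and $\dim_H\underline J(\alpha)=0$ if $\beta\geq2^{1-r}$.
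\end{enumerate}
\end{teo}

Replacing $\phi$ by $-\phi$ gives the spectra for $\alpha<\alpha_0$. The analogue of the variational formula of \cite{ij} would predict the value $1-\beta$, which is none of the three answers. We do not assume Furstenberg's conjecture on invariant measures. Any unknown measures enter only through $\alpha_m$ and $\alpha_M$.

Our second result is a pointwise form of Rudolph's theorem with no dynamical hypothesis on the measure.

\begin{teo}\label{equi}
Let $\nu$ be a Borel probability measure on $\T$ such that the limit
\[\lim_{\rho\to0}\frac{\log\nu(B(x,\rho))}{\log\rho}\]
exists and is positive for $\nu$-almost every $x$. Then $(s_nx)_{n\ge1}$ is uniformly distributed for $\nu$-almost every $x$. The same holds for the averages over the cubes $0\le i_1,\dots,i_r<N$.
\end{teo}

The theorems of Host \cite{ho} and of Hochman and Shmerkin \cite{hs} give uniform distribution under a single map. They need $\nu$ to be invariant under another map, or to have a statistically regular structure at small scales. In Theorem \ref{equi} the measure may look atomic at most scales. The existence of the limit cannot be dropped, by part (2) of Theorem \ref{main}.

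Both theorems are deduced from Theorem \ref{structure}. It says that \emph{every} orbit is uniformly distributed outside a family of macroscopic simplices of exponents, on which it carries no information. In Section \ref{model} we attach a complexity to each simplex of exponents, and we use the Subspace Theorem to show that well spread simplices are independent. The main step is in Section \ref{small}. There we prove that the complexity per unit length does not drop from a large simplex to a typical small one, however many scales lie in between. Rudolph's theorem can then be applied at the smallest scale, which is done in Section \ref{orbits}. The upper and lower spectra are computed in Section \ref{spectra}, and Section \ref{examples} contains examples.

\section{Geometric model and complexity}\label{model}
Logarithms are in base $2$, and $Q=q_1\cdots q_r$. We write $\|z\|$ for the distance from $z$ to the nearest integer. Implied constants never depend on the point $x$ or on the position of a simplex.

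\subsection{Invariant measures}
We use measure rigidity in the following form.

\begin{teo}[Rudolph \cite{ru}]
Let $\mu$ be a probability measure which is invariant and ergodic for the semigroup generated by $q_1$ and $q_2$. Then either $\mu=\lambda$ or $\mu$ has zero entropy for $\times q_1$.
\end{teo}

By the ergodic decomposition, every $\mu\in\mathcal M$ can therefore be written as
\begin{equation}\label{rudolph}
\mu=(1-w)\lambda+w\mu_0,
\end{equation}
where $w\in[0,1]$ and $\mu_0$ is a $\times q_1$-invariant probability measure of zero entropy.

\subsection{Complexity and dimension}
Let $K(\omega)$ be the prefix-free Kolmogorov complexity of a binary word $\omega$, relative to a fixed oracle (see \cite{lv}). It serves only to organise counting arguments, and we need just two of its properties.
\begin{itemize}
\item[(K1)] $\sum_\omega2^{-K(\omega)}\leq1$.
\item[(K2)] Suppose that a fixed algorithm, which may consult the oracle, computes $\omega$ from $\omega_1,\dots,\omega_n$ and an auxiliary word of length $k$. Then $K(\omega)\leq\sum_jK(\omega_j)+k+O_n(\log(k+2))$.
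\end{itemize}
For $y\in\T$ and real $\ell\geq0$, let $I_\ell(y)$ be the dyadic interval of length $2^{-\lfloor\ell\rfloor}$ containing $y$. Let $K_\ell(y)$ be the complexity of the first $\lfloor\ell\rfloor$ binary digits of $y$. The next lemma is standard (compare \cite{br,ll}).

\begin{lema}\label{basic}
The following statements hold.
\begin{enumerate}
\item The set $\{x:\liminf K_n(x)/n\leq s\}$ has Hausdorff dimension at most $s$. The set $\{x:K_n(x)/n\to0\}$ has packing dimension zero.
\item If $\nu$ is a probability measure, then $K_n(x)\geq-\log\nu(I_n(x))-2\log n$ for $\nu$-almost every $x$ and all large $n$. For a suitable oracle we also have $K_n(x)\leq-\log\nu(I_n(x))+O(\log n)$.
\item Let $\mu_0$ be $\times q_1$-invariant with zero entropy, and let $\epsilon>0$. For every large $\ell$ there is an open set $U$ with $\mu_0(U)\geq3/4$ on which $K_\ell\leq\epsilon\ell$.
\end{enumerate}
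\end{lema}

\begin{proof}
(1) Let $s'>s$. For each $n_0$, the first set is covered by the dyadic intervals whose words have some length $n\geq n_0$ and complexity at most $s'n$. By (K1), the $s'$-th powers of their lengths have sum at most $1$. Also by (K1), the set on which $K_n\leq\epsilon n$ for all $n\geq n_0$ has upper box dimension at most $\epsilon$.

(2) By (K1), the first inequality fails on a set of measure at most $n^{-2}$, and we apply the Borel--Cantelli lemma. For the second, let the oracle list, for each $n$, a Shannon code for the distribution of $I_n$ under $\nu$.

(3) Given $\epsilon'>0$, choose $k$ so that the first $k$ digits in base $q_1$ have a prefix code of expected length at most $\epsilon'k$. Coding consecutive blocks describes the first $nk$ digits with expected length at most $\epsilon'nk$. If $q_1^{nk}\geq2^\ell$, these digits determine $I_\ell$ up to $O(1)$ choices. Hence $\int K_\ell\,d\mu_0=o(\ell)$. Now use Markov's inequality, and note that adjacent dyadic intervals have the same complexity up to $O(1)$.
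\end{proof}

\subsection{Simplices of exponents}
For $p\in[0,\infty)^r$ write $|p|$ for the sum of the coordinates, and put
\[u(p):=\prod_{i=1}^rq_i^{\lfloor p_i/\log q_i\rfloor}\in\Sigma,\qquad\text{so that}\quad 2^{|p|}/Q\leq u(p)\leq2^{|p|}.\]
Since the $q_i$ are pairwise coprime, $u$ takes the coordinatewise minimum $p\wedge p'$ and maximum $p\vee p'$ to the greatest common divisor and the least common multiple. By a \emph{simplex} we always mean a set
\[\Delta=\Delta(p,\ell):=\{z\in\R^r:z_i\geq p_i\text{ for all }i,\ |z|\leq|p|+\ell\},\qquad \ell\geq0.\]
It has \emph{corner} $p$, \emph{size} $|\Delta|=\ell$, and \emph{levels} $[|p|,|p|+\ell]$. The \emph{hull} of a finite family of simplices is the smallest simplex containing them. Its corner is the minimum of the corners, and its top level is the maximum of the top levels. If $\Delta,\Delta'$ have corners $p,p'$ and top levels $t,t'$, then
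\begin{equation}\label{modular}
|\hull(\Delta,\Delta')|=|\Delta|+|\Delta'|-\big(\min\{t,t'\}-|p\vee p'|\big).
\end{equation}
The last bracket is nonnegative exactly when the simplices meet, and it is then the size of their intersection. In particular $|\hull(\Delta,\Delta')|\geq|\Delta|+|\Delta'|$ if the interiors are disjoint.

\begin{defi}
Fix $x\in\T$. The \emph{complexity} of $\Delta=\Delta(p,\ell)$ is
\[H(\Delta):=K_\ell(u(p)x).\]
\end{defi}

Thus $H(\Delta)$ measures the information needed to know all the points $u(z)x$, $z\in\Delta$, to a bounded precision.

Let $\Delta_j=\Delta(p^j,\ell_j)$, $1\leq j\leq n$, be contained in $\Delta=\Delta(p,L)$, with $L\geq2$. The integers $m_j=u(p^j)/u(p)$ satisfy $m_j\leq Q2^{L-\ell_j}$, and each is specified by $O(\log L)$ bits. Put
\[B:=\{z\in\T:\|m_jz\|\leq4Q2^{-\ell_j}\text{ for all }j\}.\]
Then
\begin{equation}\label{bohr}
H(\Delta)\leq\sum_{j=1}^nH(\Delta_j)+L+\log\lambda(B)+O_n(\log L).
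\end{equation}
Indeed, the point $y_0=u(p)x$ lies in $Y=\{y:m_jy\in I_{\ell_j}(m_jy_0)\text{ for all }j\}$. The dyadic intervals of length $2^{-\lfloor L\rfloor}$ which meet $Y$ can be listed from the words defining the $H(\Delta_j)$. They all lie in $y_0+B$, so there are at most $2^L\lambda(B)$ of them. Now (K2) gives \eqref{bohr}.

\begin{lema}\label{elementary}
Let $\Delta$ be a simplex of size $L\geq2$.
\begin{enumerate}
\item If $\Delta_1\subset\Delta$, then
\[H(\Delta_1)-O(\log L)\leq H(\Delta)\leq H(\Delta_1)+L-|\Delta_1|+O(\log L).\]
\item If $\Delta_1$ and $\Delta_2$ meet and have hull $\Delta$, then
\[H(\Delta)\leq H(\Delta_1)+H(\Delta_2)+O(\log L).\]
\end{enumerate}
\end{lema}

\begin{proof}
(1) Since $m_1\leq Q2^{L-\ell_1}$, the word of $\Delta$ and the integer $m_1$ determine the word of $\Delta_1$ up to $O(1)$ choices. The second inequality is \eqref{bohr} with $n=1$.

(2) The integers $m_1,m_2$ are coprime. The point $p^1\vee p^2$ lies in both simplices, so $m_2=u(p^1\vee p^2)/u(p^1)\leq Q2^{\ell_1}$, and likewise $m_1\leq Q2^{\ell_2}$. For $z\in B$ write $m_jz=k_j+\epsilon_j$, with $k_j\in\Z$ and $|\epsilon_j|\leq4Q2^{-\ell_j}$. The integer $m_2k_1-m_1k_2=m_1\epsilon_2-m_2\epsilon_1$ has modulus at most $8Q^2$, and it determines each $k_j$ modulo $m_j$. Choose $j$ so that $\Delta_j$ and $\Delta$ have the same top level. Then $|z-k_j/m_j|=O(2^{-L})$. Hence $\lambda(B)=O(2^{-L})$, and \eqref{bohr} applies.
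\end{proof}

\subsection{Sparse families}
For a nonzero integer $k$, let $k^*$ be its largest positive divisor coprime to $Q$. We need the following consequence of the Subspace Theorem.

\begin{teo}[{Evertse \cite[Corollary 1]{ev}}]\label{evertse}
Let $n\geq2$, $c>0$ and $0<\delta\leq1$. There are only finitely many $(x_1,\dots,x_n)\in\Z^n$ with greatest common divisor $1$ such that $x_1+\dots+x_n=0$, no proper nonempty subsum vanishes, and
\[x_1^*\cdots x_n^*\leq c\max_j|x_j|^{1-\delta}.\]
\end{teo}

Results on $S$-unit equations were applied to the sequence $(s_nx)$ by Philipp \cite{ph}. Here we need coefficients of exponential size, with the best possible exponent.

\begin{defi}
A finite family of simplices is \emph{sparse} if $\sum_{\Delta\in F}|\Delta|\leq|\hull F|$ for every nonempty subfamily $F$.
\end{defi}

\begin{prop}\label{sparse}
Given $n$ and $\epsilon\in(0,1)$ there is $L_0$ with the following property. If $\Delta_1,\dots,\Delta_n$ is a sparse family in a simplex $\Delta$ of size $L\geq L_0$, then
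\[H(\Delta)\leq\sum_{j=1}^nH(\Delta_j)+L-\sum_{j=1}^n|\Delta_j|+\epsilon L.\]
\end{prop}

\begin{proof}
Keep the notation of \eqref{bohr}. Put $\delta=\epsilon/(2n)$ and $M_j=2^{\ell_j-\delta L}$. We claim that for large $L$ there is no nontrivial relation $\sum c_jm_j=0$ with integers $|c_j|\leq M_j$.

Otherwise, take a minimal vanishing subsum of nonzero terms, indexed by a set $F$. Then $\#F\geq2$. Let $D$ be the greatest common divisor of its terms, $x_j=c_jm_j/D$ and $X=\max_{F}|x_j|$. Let $m_F=\gcd\{m_j:j\in F\}$. For each prime dividing $Q$, consider an index $j\in F$ for which it divides $m_j$ to the lowest power. This shows that $D/D^*$ divides $m_F\prod_F(|c_j|/c_j^*)$. Since $x_j^*=c_j^*/D^*$, we get
\[D\prod_{j\in F}x_j^*\leq m_F\prod_{j\in F}|c_j|.\]
Let $i\in F$ be such that $\Delta_i$ has the highest top level. Then $m_F/m_i\leq Q2^{\ell_i-|\hull F|}$ and $X\geq|c_i|m_i/D$. By sparseness,
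\[\frac1X\prod_{j\in F}x_j^*\leq\frac{m_F}{m_i}\prod_{j\in F\setminus\{i\}}|c_j|\leq Q\,2^{\sum_F\ell_j-|\hull F|-\delta L}\leq Q2^{-\delta L}.\]
In particular $X\geq2^{\delta L}/Q$. On the other hand $X\leq Q2^L$, so $\prod_Fx_j^*\leq Q^2X^{1-\delta}$, and Theorem \ref{evertse} bounds $X$ in terms of $n$ and $\delta$. This proves the claim.

For each $j$ with $M_j\geq1$, let $P_j$ be the Fej\'er kernel of degree $\lfloor M_j\rfloor$. It is nonnegative, it has mean $1$, and $P_j(t)\geq M_j/3$ for $\|t\|\leq1/(4M_j)$. For large $L$ this bound applies to $t=m_jz$ for all $z\in B$. By the claim, $\int\prod_jP_j(m_jz)\,dz=1$. Therefore $\lambda(B)\leq\prod_{j=1}^n(3/M_j)$, since the factors with $M_j<1$ exceed $1$. The result follows from \eqref{bohr}.
\end{proof}

\section{Complexity at small scales}\label{small}
Lemma \ref{elementary} implies that small simplices have, \emph{on average}, at least as much complexity per unit length as a large one. In this section we show that this is true of \emph{most} of them. Proposition \ref{sparse} applies only across a bounded range of scales, and its errors cannot be summed over all scales. So we use it only to rule out jumps, and we rule out a slow decrease by a martingale argument.

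\subsection{Cells}
A \emph{grid} of mesh $\ell$ is a translate of $\ell\Z^r$. Its \emph{cells} are the simplices of size $\ell$ with corner in the grid. For a nonempty finite set $F$ of cells, $\spn F:=|\hull F|/\ell$ is an integer. We call $F$ \emph{tight} if it is sparse and $\#F=\spn F$. By Proposition \ref{sparse}, tight sets of bounded cardinality satisfy
\begin{equation}\label{tight}
H(\hull F)\leq\sum_{C\in F}H(C)+o(\ell)\qquad(\ell\to\infty).
\end{equation}
The next lemma is a case of Edmonds' construction of matroids from submodular functions \cite{ed}.

\begin{lema}\label{matroid}
Let $\mathcal S$ be a finite set of cells and let $\mathcal I\subset\mathcal S$ be a maximal sparse subset. Then $\mathcal I$ is a disjoint union of tight sets whose hulls contain all the cells of $\mathcal S$. No sparse subset of $\mathcal S$ has more than $\#\mathcal I$ elements.
\end{lema}

\begin{proof}
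Singletons are tight. If $F,F'\subset\mathcal I$ are tight and share a cell, then by \eqref{modular}
\[\#(F\cup F')\geq\spn F+\spn F'-\spn(F\cap F')\geq\spn(F\cup F'),\]
so $F\cup F'$ is tight. Hence the maximal tight subsets $F_i$ partition $\mathcal I$. If $C\in\mathcal S\setminus\mathcal I$, there is a nonempty $F\subset\mathcal I$ with
\[\#F+1>\spn(F\cup\{C\})\geq\spn F\geq\#F.\]
So $F$ is tight and $C\subset\hull F$. Finally, a sparse set has at most $\spn F_i=\#F_i$ cells in $\hull F_i$.
\end{proof}

\subsection{The tree of corners}
Let $\e_1,\dots,\e_r$ be the standard basis and $\e_0=0$. The \emph{children} of $\Delta(p,2\ell)$ are the $r+1$ simplices $\Delta(p+\ell\e_i,\ell)$. They have disjoint interiors. Any two of them share a vertex, and their hull is the parent. Define
\[h(\Delta):=\frac{H(\Delta)+|\Delta|^{1/2}}{|\Delta|},\qquad
\delta(\Delta):=\frac1{r+1}\sum_{\Delta'\text{ child of }\Delta}h(\Delta')-h(\Delta).\]
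The square root is there to absorb the logarithmic errors. For large simplices $0\leq h\leq2$. Put $C_0=2r+3$.

\begin{lema}\label{drift}
If $\Delta$ is large enough, then $\delta(\Delta)\geq0$. Moreover, for every child $\Delta'$, both $|h(\Delta')-h(\Delta)|$ and $|h(\Delta')-h(\Delta)-\delta(\Delta)|$ are at most $C_0\delta(\Delta)$.
\end{lema}

\begin{proof}
Let $z_0\leq\dots\leq z_r$ be the values of $h$ on the children. Lemma \ref{elementary}(2) gives $h(\Delta)\leq(z_0+z_1)/2$ for large $\Delta$. Since $r\geq2$,
\[\delta(\Delta)\geq\frac1{r+1}\sum_{i=2}^r\Big(z_i-\frac{z_0+z_1}2\Big)\geq\frac{z_r-z_0}{2(r+1)}.\]
As $h(\Delta)+\delta(\Delta)$ is the mean of the $z_i$, the lemma follows.
\end{proof}

Say that $\Delta$ is \emph{$(k,\eta)$-flat} if $h\leq h(\Delta)+\eta$ on all its descendants of generation $k$. Below a flat simplex, downward jumps of $h$ are much rarer than upward ones.

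\begin{lema}\label{jumps}
Let $v,\epsilon\in(0,1)$. There are $k\in\N$ and $\eta>0$ such that the following holds for every $m\geq k$. Let $\Delta$ be $(k,\eta)$-flat and large enough in terms of $v,\epsilon,m$. If $\Delta'$ is a uniformly random descendant of generation $m$, then
\[\E\big(h(\Delta)-h(\Delta')-2v\big)^+\leq\epsilon\,\E\big(h(\Delta')-h(\Delta)\big).\]
\end{lema}

\begin{proof}
Let $\gamma=\log(r+1)>1$ and $C_1=3^r(r+1)$. Choose $M$ with $C_1M^{1-\gamma}\leq\epsilon/3$. Put $\eta=v/(3M)$ and choose $k$ with $(r+1)2^{-k}\leq\eta$.

Let $N=2^m$. We call the $N^\gamma$ descendants of generation $m$ \emph{leaves}. They are cells of a grid of mesh $\ell=|\Delta|/N$. For $s\in[0,2]$ let $\mathcal S(s)$ be the set of leaves with $h\leq s$. Let $N^\gamma\pi(s)$ be its cardinality, and let $N\rho(s)$ be the largest cardinality of a sparse subset. Terms $o(1)$ tend to zero as $|\Delta|\to\infty$ with $m$ fixed.

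\emph{Step 1: $\pi(s)\leq\rho(s)$.} Starting from $\Delta$, keep two random children of each simplex kept so far. This selects $N$ leaves. They form a sparse family, by induction and \eqref{modular}, because different children have disjoint interiors. Every leaf is equally likely to be selected, so on average $N\pi(s)$ of the selected leaves lie in $\mathcal S(s)$.

\emph{Step 2: a lower bound for the mean increment.} Go through the leaves in increasing order of $h$, keeping a leaf whenever the set kept remains sparse. By Lemma \ref{matroid}, the resulting set $\mathcal B$ has $N\rho(s)$ elements in $\mathcal S(s)$ for every $s$. By Step 1 we have $\#\mathcal B=N$, so $\mathcal B$ is tight with hull $\Delta$. Now \eqref{tight} gives
\[h(\Delta)\leq\frac1N\sum_{C\in\mathcal B}h(C)+o(1)=\int_0^2(1-\rho(s))\,ds+o(1).\]
Since $\E h(\Delta')=\int_0^2(1-\pi(s))\,ds$, we obtain
\begin{equation}\label{greedy}
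\E\big(h(\Delta')-h(\Delta)\big)\geq\int_0^2(\rho(s)-\pi(s))\,ds-o(1).
\end{equation}

\emph{Step 3: if $s\leq h(\Delta)-v$, then every tight $F\subset\mathcal S(s)$ has $\#F<N/M$.} Suppose not, and let $A=\hull F$. Then $|A|\geq|\Delta|/M$, and $H(A)\leq(h(\Delta)-v)|A|+o(|\Delta|)$ by \eqref{tight}. Call the descendants of generation $k$ \emph{tiles}. They have size $t=2^{-k}|\Delta|$. Let $A'$ be the hull of the tiles which contain a leaf of $F$. Then $|A|\leq|A'|\leq|A|+(r+1)t$, so $H(A')\leq H(A)+\eta|\Delta|+o(|\Delta|)$.

The union of the tiles is connected and has hull $\Delta$. So if $A'\neq\Delta$, some tile meets $A'$ without being contained in it. Replace $A'$ by its hull with this tile. By \eqref{modular} and integrality, the size grows by exactly $t$. By Lemma \ref{elementary}(2) and flatness, the complexity grows by at most $(h(\Delta)+\eta)t+o(|\Delta|)$. Repeating this until we reach $\Delta$, we find
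\begin{align*}
H(\Delta)&\leq(h(\Delta)-v)|A|+\eta|\Delta|+(h(\Delta)+\eta)(|\Delta|-|A|)+o(|\Delta|)\\
&\leq(h(\Delta)-\eta+o(1))|\Delta|.
\end{align*}
This is impossible for large $\Delta$.

\emph{Step 4: conclusion.} A simplex of size $j\ell$, with $1\le j\leq N$, contains at most $C_1j^\gamma$ leaves. Indeed, if $j\leq2^i<2j$, it meets at most $3^r$ descendants of size $2^i\ell$, and each has $2^{i\gamma}$ leaves. Let $s\leq h(\Delta)-v$, and cover $\mathcal S(s)$ by the hulls of tight sets $F_i$ as in Lemma \ref{matroid}. By Step 3,
\[N^\gamma\pi(s)\leq C_1\sum_i(\#F_i)^\gamma\leq C_1(N/M)^{\gamma-1}N\rho(s).\]
Thus $\rho(s)\geq3\pi(s)/\epsilon$. Put
\[Z=\E\big(h(\Delta)-h(\Delta')-v\big)^+=\int_0^{(h(\Delta)-v)^+}\pi(s)\,ds.\]
By Step 1 and \eqref{greedy}, $\E(h(\Delta')-h(\Delta))\geq(3/\epsilon-1)Z-o(1)$. If the left side of the inequality in the lemma is zero, Lemma \ref{drift} finishes the proof. Otherwise $Z\geq vN^{-\gamma}$, so for large $\Delta$ the term $o(1)$ is at most $Z$. Then $\E(h(\Delta')-h(\Delta))\geq Z/\epsilon$, as required.
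\end{proof}

\subsection{Passing through many scales}
Given a simplex $\Delta_0$, let $\Delta_{i+1}$ be a uniformly random child of $\Delta_i$, and write $h_i=h(\Delta_i)$. The essential feature of the next result is its uniformity in $n$.

\begin{prop}\label{monotone}
For every $\epsilon>0$ there are $m\in\N$ and $\ell_0$ with the following property. If $n$ is a positive multiple of $m$ and $|\Delta_0|\geq2^{n+m}\ell_0$, then
\[\frac1m\sum_{j=0}^{m-1}\E(h_j-h_{j+n})^+\leq\epsilon.\]
\end{prop}

\begin{proof}
Let $S>8$ be a large integer, $\epsilon_1=8/S$ and $v=2^{-S}$. Take $k,\eta$ from Lemma \ref{jumps} applied to $v,\epsilon_1$. We will choose $m\geq k$ below, and then $\ell_0$ so that Lemmas \ref{drift} and \ref{jumps} apply to all simplices of size at least $\ell_0$. Put $\delta_i=\delta(\Delta_i)\geq0$ for $i<n+m$. Then
\begin{equation}\label{budget}
\E\sum_i\delta_i=\E h_{n+m}-h_0\leq2.
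\end{equation}
For any $\delta\geq0$ we have $\sum_{s=1}^S\min\{2^s\delta^2,2^{-s}\}\leq4\delta$. So there is a non-random $\tau\in[v,1]$ with
\begin{equation}\label{threshold}
\E\sum_i\min\{\delta_i^2/\tau,\tau\}\leq\epsilon_1.
\end{equation}
Call $i$ \emph{big} if $\delta_i>\tau$, and let $W$ be the number of big indices. The variables
\[\zeta_i=(h_{i+1}-h_i-\delta_i)\mathbf 1_{\{\delta_i\leq\tau\}}\]
are martingale differences. By \eqref{threshold} and Lemma \ref{drift},
\[\tau\,\E W\leq\epsilon_1,\qquad\E\sum_i\zeta_i^2\leq C_0^2\tau\epsilon_1.\]

Fix $j$ and divide $[j,j+n)$ into blocks $I=[i,i+m)$. Put $X_I=h_{i+m}-h_i$ and $Z_I=\sum_{l\in I}\zeta_l$. If $I$ has no big index, then $-X_I\leq-Z_I$. For any block, the inequality $|Z_I|\leq\tau+Z_I^2/\tau$ gives
\[-X_I\leq-Z_I+\tau+Z_I^2/\tau+2v+(-X_I-2v)^+.\]
We use the latter bound on the at most $W$ blocks with a big index. Since $v\leq\tau$,
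\[(h_j-h_{j+n})^+\leq\Big|\sum_IZ_I\Big|+3\tau W+\frac1\tau\sum_IZ_I^2+\sum_I(-X_I-2v)^+.\]
By orthogonality of the $\zeta_i$, the first three terms have total expectation at most $C_0\epsilon_1^{1/2}+(3+C_0^2)\epsilon_1$. In the last sum, the blocks which start at a flat simplex contribute at most $2\epsilon_1$ in expectation, by Lemma \ref{jumps} and \eqref{budget}. Each other block contributes at most $2$.

If $\Delta_i$ is not flat, then $h_{i+k}-h_i>\eta$ with conditional probability at least $(r+1)^{-k}$. In that event $\delta_i+\dots+\delta_{i+k-1}>\eta/C_0$. By \eqref{budget}, the expected number of $i<n$ with $\Delta_i$ not flat is therefore at most $2kC_0(r+1)^k/\eta$. This bound does not depend on $m$, and each $i$ starts a block for just one value of $j$. So for large $m$ the average over $j$ of the remaining contribution is at most $\epsilon_1$. The total is at most $C_0\epsilon_1^{1/2}+(6+C_0^2)\epsilon_1$, which is less than $\epsilon$ if $S$ is large.
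\end{proof}

\section{Structure of the orbits}\label{orbits}
In this section we describe an arbitrary orbit on the macroscopic scale. We then prove Theorem \ref{equi} and the first part of Theorem \ref{main}.

\subsection{Scaling limits}
Fix $x\in\T$. We call a sequence $T_n\to\infty$ \emph{admissible} if
\begin{itemize}
\item $H(T_n\Delta)/T_n$ converges to a continuous function $\HH(\Delta)$, uniformly over the simplices in any bounded set, and
\item the images of Lebesgue measure on $[0,\infty)^r$ under $p\mapsto(p,u(T_np)x)$ converge vaguely to a measure $d\mu_p(y)\,dp$.
\end{itemize}
Every sequence tending to infinity has an admissible subsequence. For the first condition, Lemma \ref{elementary}(1) supplies equicontinuity up to errors $o(1)$. Since $q_iu(p)=u(p+\e_i\log q_i)$, we have $\mu_p\in\mathcal M$ for almost every $p$. The function $\HH$ vanishes on simplices of size zero. By Lemma \ref{elementary} and Proposition \ref{sparse} it has the following properties.
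\begin{itemize}
\item[(H1)] If $\Delta'\subset\Delta$, then $\HH(\Delta')\leq\HH(\Delta)\leq\HH(\Delta')+|\Delta|-|\Delta'|$.
\item[(H2)] If $\Delta$ meets $\Delta'$, then $\HH(\hull(\Delta,\Delta'))\leq\HH(\Delta)+\HH(\Delta')$.
\item[(H3)] If $(\Delta_j)$ is a sparse family in $\Delta$, then $\HH(\Delta)\leq\sum\HH(\Delta_j)+|\Delta|-\sum|\Delta_j|$.
\end{itemize}
Write $\Omega_T=\Delta(0,T)$ and
\[\HH(T):=\HH(\Omega_T)=\lim_{n\to\infty} K_{TT_n}(x)/T_n.\]
Let $N(T)=\#\{s\in\Sigma:s\leq2^T\}$. The level sets of $u$ are congruent boxes indexed by $\Sigma$, so for all $T>0$
\begin{equation}\label{average}
\lim_{n\to\infty}A_{N(TT_n)}\phi(x)=\frac1{\vol\Omega_T}\int_{\Omega_T}\int\phi\,d\mu_p\,dp.
\end{equation}
A simplex is \emph{null} if it has positive size and $\HH(\Delta)=0$. Let $\mathcal N$ be the union of the null simplices.

\begin{teo}\label{structure}
For every $x\in\T$ and every admissible sequence the following hold.
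\begin{enumerate}
\item Each null simplex in $\Omega_T$ lies in one which is maximal in $\Omega_T$. The maximal ones are pairwise disjoint, and the sum of their sizes is at most $T-\HH(T)$.
\item The function $T\mapsto\HH(T)$ is constant on the levels of any null simplex.
\item We have $\mu_p=\lambda$ for almost every $p\notin\mathcal N$.
\end{enumerate}
\end{teo}

We first show that a failure of uniform distribution produces a null simplex of comparable size.

\begin{lema}\label{weak}
Let $\Omega$ be a simplex of positive size. Suppose that the average of $\mu_p$ over $\Omega$ has the form \eqref{rudolph} with $w>0$. Then $\Omega$ contains a null simplex of size at least $c(w)|\Omega|$, where $c(w)=(w/(2\,r!))^{1/(r-1)}$.
\end{lema}

\begin{proof}
Let $0<\epsilon<w/(12r+4)$. Take $m,\ell_0$ from Proposition \ref{monotone} applied to $\epsilon^2$. Put $L_n=T_n|\Omega|$, and let $p$ be uniformly distributed in $T_n\Omega$. The law of $u(p)x$ converges to $(1-w)\lambda+w\mu_0$. By Lemma \ref{basic}(3), after increasing $\ell_0$ we have
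\begin{equation}\label{micro}
\liminf_{n\to\infty}\mathbb P\big(h(\Delta(p,2^i\ell_0))\leq\epsilon\big)\geq3w/4\qquad(1\leq i\leq m).
\end{equation}

For large $n$ choose a multiple $d_n$ of $m$ such that $R_n=2^{d_n+m}\ell_0$ lies in $(2^{-m}\epsilon L_n,\epsilon L_n]$. Run the chain of Proposition \ref{monotone} from $\Delta_0=\Delta(p,R_n)$. The corner of each $\Delta_i$ is $p$ plus an independent nonnegative vector $z$ with $|z|\leq\epsilon L_n$. So its law is within $r\epsilon$ of that of $p$ in total variation. For some $j<m$ we have $\E(h_j-h_{j+d_n})^+\leq\epsilon^2$, and hence $\mathbb P(h_j>h_{j+d_n}+\epsilon)\leq\epsilon$. The size of $\Delta_{j+d_n}$ is $2^{m-j}\ell_0$. With $\ell=2^{-j}R_n$, it follows from \eqref{micro} that
\[\mathbb P\big(h(\Delta(p,\ell))\leq2\epsilon\big)\geq3w/4-(2r+1)\epsilon-o(1).\]
Requiring also that $\Delta(p,\ell)\subset T_n\Omega$ costs at most $r\epsilon$, and leaves probability at least $w/2$ for large $n$.

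Put $Y=L_n/\ell$, so that $Y\leq2^{2m}/\epsilon$. By averaging over translates, some grid of mesh $\ell$ has at least $wY^r/(2\,r!)$ cells in $T_n\Omega$ with $h\leq2\epsilon$. Cover them by the hulls of tight sets $F_i$ as in Lemma \ref{matroid}. Then $\sum\#F_i\leq Y$, and $\hull F_i$ contains at most $(\#F_i)^r$ cells. Hence some $\#F_i$ is at least $c(w)Y$. By \eqref{tight}, the hull of this set is a simplex in $T_n\Omega$ of size at least $c(w)L_n$ and complexity at most $(2\epsilon+o(1))L_n$.

Letting $n\to\infty$ along a subsequence, we find $\Delta\subset\Omega$ with $|\Delta|\geq c(w)|\Omega|$ and $\HH(\Delta)\leq2\epsilon|\Omega|$. Now let $\epsilon\to0$ and use compactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
(1) Maximal null simplices exist by compactness, and they are disjoint by (H2). By (H3) it is enough to show that any finite family $\Delta(p^j,\ell_j)$ of them is sparse. The corners are distinct, so the family $\Delta(p^j,t\ell_j)$ is sparse for small $t>0$. Suppose it is not sparse for $t=1$. By continuity there is $t\in(0,1)$ for which it is sparse and some subfamily with at least two members has total size equal to the size of its hull. This hull is null by (H1) and (H3). It meets two different maximal null simplices, which contradicts (H2).

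(2) If $\Delta(p,\ell)$ is null, apply (H2) to it and to $\Omega_{|p|}$. Their hull is $\Omega_{|p|+\ell}$.

(3) By (1), $\mathcal N$ is a countable union of simplices. Apply the Lebesgue differentiation theorem. For almost every $p\notin\mathcal N$, as $\ell\to0$, the relative volume of $\mathcal N$ in $\Delta(p,\ell)$ tends to zero and the average of $\mu_z$ over $z\in\Delta(p,\ell)$ tends to $\mu_p$. If $\mu_p\neq\lambda$, the weights $w$ of these averages in \eqref{rudolph} stay bounded away from zero. By Lemma \ref{weak}, so does the relative volume of $\mathcal N$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{equi}}
The set where $\nu(I_n(x))<n^{-2}\nu(B(x,2^{-n}))$ has measure $O(n^{-2})$. So for $\nu$-almost every $x$, the quotient $-\log\nu(I_n(x))/n$ tends to the local dimension $\gamma(x)>0$. With the oracle of Lemma \ref{basic}(2), we get $K_n(x)/n\to\gamma(x)$ almost everywhere. For such $x$ and any admissible sequence, $\HH(T)=\gamma(x)T$ is strictly increasing. By Theorem \ref{structure} there are no null simplices, and $\mu_p=\lambda$ for almost every $p$. Integrating over $\Omega_1$, or over $\prod_i[0,\log q_i]$, gives the two assertions. \qed

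\subsection{Proof of part (1) of Theorem \ref{main}}
Suppose that $A_N\phi(x)\to\alpha\neq\alpha_0$, and take any admissible sequence. The right side of \eqref{average} equals $\alpha$ for all $T$. Differentiating, for almost every $T$ the mean of $\int\phi\,d\mu_p$ over the face $|p|=T$ is $\alpha$. By Theorem \ref{structure}(3) and Fubini's theorem, almost every such face meets $\mathcal N$. By Theorem \ref{structure}(2), the Lipschitz function $\HH(T)$ has derivative zero almost everywhere. Thus $\HH(1)=0$. Since this holds for all admissible sequences, $K_n(x)/n\to0$. This conclusion does not involve $\phi$ or $\alpha$, and Lemma \ref{basic}(1) completes the proof. \qed

\section{The upper and lower spectra}\label{spectra}
In this section we prove parts (2) and (3) of Theorem \ref{main}. To a countable family of intervals $[t_k,t_k+\ell_k]\subset(0,\infty)$ we associate the functions
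\[f_k(T)=\min\{(T-t_k)^+,\ell_k\},\qquad\sigma(T)=\sum_kf_k(T),\qquad a(T)=\sum_kf_k(T)^r.\]
If the intervals are the levels of disjoint simplices, then $\sigma(T)$ is their total size inside $\Omega_T$, and $a(T)/T^r$ is the proportion of $\Omega_T$ which they fill. We will use the identity
\begin{equation}\label{calculus}
\min_{z\geq0}\frac{A+z^r}{(t+z)^r}=\Phi(A/t^r)\qquad(A,t>0).
\end{equation}
It holds because the quotient strictly decreases until $z^{r-1}=A/t$ and increases afterwards.

\subsection{Upper bounds}
By \eqref{average} and Theorem \ref{structure}(3), along an admissible sequence we have
\begin{equation}\label{volume}
\lim_{n\to\infty}A_{N(TT_n)}\phi(x)\leq\alpha_0+(\alpha_M-\alpha_0)\frac{\vol(\mathcal N\cap\Omega_T)}{\vol\Omega_T}.
\end{equation}
Let $x\in\overline J(\alpha)$, and choose an admissible sequence with $A_{N(T_n)}\phi(x)\to\alpha$. If $\ell_j$ are the sizes of the maximal null simplices in $\Omega_1$, then
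\[\beta\leq\sum_j\ell_j^r\leq\Big(\sum_j\ell_j\Big)^r\leq(1-\HH(1))^r.\]
Hence $\liminf K_n(x)/n\leq1-\beta^{1/r}$. Lemma \ref{basic}(1) gives the upper bound in part (2).

For the lower spectrum we have to solve an extremal problem.

\begin{lema}\label{extremal}
Let $0<d<1$ and $\beta>0$. Suppose that a family of intervals, which may overlap, satisfies $\sigma(T)\leq(1-d)T$ and $a(T)\geq\beta T^r$ for all $T>0$. Then $\beta\leq\Psi(d)$.
\end{lema}

\begin{proof}
Since $a\leq\sigma^r$ we have $\beta<1$. Put $b=\Phi^{-1}(\beta)$. We must show that $b\leq R(d)$.

The function $\psi(T)=T-\sigma(T)$ is continuous and at least $dT$. Let $\psi_*(T)=\min_{T'\geq T}\psi(T')$. Call the maximal open intervals on which $\psi_*$ is constant \emph{gaps}, and let $G$ be the rest of $(0,\infty)$. The endpoints of each gap are finite and positive, so they lie in $G$. On $G$ we have $\psi=\psi_*$. Hence $\sigma(t+s)-\sigma(t)=s$ for a gap $(t,t+s)$. Each interval $(t_k,t_k+\ell_k)$ lies in a gap, because $\psi$ does not increase on it.

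Let $T\in G$. Each $f_k$ either vanishes at $T$ or is constant after $T$. Thus for $z\geq0$,
\[\beta(T+z)^r\leq a(T+z)\leq a(T)+(\sigma(T+z)-\sigma(T))^r\leq a(T)+z^r.\]
By \eqref{calculus}, $a(T)\geq bT^r$ on $G$.

Let $\kappa=\sup_Ga/\sigma^r\in(0,1]$. For a gap $(t,t+s)$ put $\xi=s/\sigma(t)$. The inequality $\sigma(t+s)\leq(1-d)(t+s)$ says that $(1-d)t\geq(1+d\xi)\sigma(t)$. Therefore
\[\kappa\geq\frac{bt^r}{\sigma(t)^r}\geq\frac{b(1+d\xi)^r}{(1-d)^r}\geq\frac{b\,g(\xi)}{R(d)},\]
and so
\[s^r=g(\xi)\big(\sigma(t+s)^r-\sigma(t)^r\big)\leq\frac{\kappa R(d)}b\big(\sigma(t+s)^r-\sigma(t)^r\big).\]
The intervals in this gap contribute at most $s^r$ to $a$. Summing over the gaps below $T\in G$ gives $a(T)\leq\kappa R(d)\sigma(T)^r/b$. Taking the supremum, $b\leq R(d)$.
\end{proof}

Let $x\in\underline J(\alpha)$, and suppose that $\liminf K_n(x)/n\geq d$ with $0<d<1$. Along an admissible sequence, $\HH(T)\geq dT$ for all $T$. A null simplex $\Delta(p,\ell)$ satisfies $d(|p|+\ell)\leq\HH(|p|)\leq|p|$, by Theorem \ref{structure}(2). It is therefore contained in a null simplex which is maximal in the whole orthant. The intersections of these with $\Omega_T$, when of positive size, are the maximal null simplices of $\Omega_T$. By Theorem \ref{structure}(1) and \eqref{volume}, their levels satisfy the hypotheses of Lemma \ref{extremal}. Thus $\beta\leq\Psi(d)$.

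It follows that $\liminf K_n(x)/n$ is at most $\Psi^{-1}(\beta)$ if $\beta<2^{1-r}$, and is zero otherwise. Lemma \ref{basic}(1) gives the upper bound in part (3).

\subsection{Lower bounds}
We prescribe blocks of digits, as Bugeaud and Liao \cite{bl} do for uniform Diophantine approximation and as is done for irregular points in \cite{fqq,us}. Theorem \ref{structure} then controls the rest of the orbit.

Choose an ergodic $\mu\in\mathcal M$ with $\int\phi\,d\mu=\alpha_M$. The pointwise ergodic theorem holds for averages over the dilates of a simplex \cite{te}. So there is a point $y$ with $A_N\phi(y)\to\alpha_M$. We use an oracle containing the digits of $y$.

\begin{lema}\label{construction}
Let $[t_k,t_k+\ell_k]$, $k\geq1$, be intervals such that $\ell_k/t_k$ is bounded and $\inf_kt_{k+1}/(t_k+\ell_k)>1$. Then the set of $x$ with
\begin{equation}\label{profile}
A_{N(T)}\phi(x)=\alpha_0+(\alpha_M-\alpha_0)\frac{a(T)}{T^r}+o(1)\qquad(T\to\infty)
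\end{equation}
has Hausdorff dimension at least $1-\limsup_{T\to\infty}\sigma(T)/T$.
\end{lema}

\begin{proof}
Define a random point $x$ by its digits in base $q_1$. In the positions $i$ with $t_k<i\log q_1\leq t_k+\ell_k$, copy the initial digits of $y$. Choose all other digits independently and uniformly. Only $O(\log n)$ of the intervals begin before $n$, so the law $\nu$ of $x$ satisfies
\[-\log\nu(I_n(x))\geq n-\sigma(n)-O(\log n).\]
By the mass distribution principle, it suffices to prove \eqref{profile} for $\nu$-almost every $x$. By Lemma \ref{basic}(2) we may assume that $K_n(x)\geq n-\sigma(n)-o(n)$.

Take an admissible sequence. Pass to a subsequence along which the family of intervals, divided by $T_n$, converges on compact subsets of $(0,\infty)$. Any two limit intervals are a positive distance apart. To a limit interval $[t,t+\ell]$ with $t<1$ and $\ell>0$ we attach the simplex $\Delta(t\e_1,\ell)\cap\Omega_1$, and we call these simplices \emph{marked}. Their total size is $\lim\sigma(T_n)/T_n\geq1-\HH(1)$, and their relative volume is $\lim a(T_n)/T_n^r$.

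By construction, $\|u(t_k\e_1)x-y\|=O(2^{-\ell_k})$. So the marked simplices are null. Moreover, $\|s\,u(t_k\e_1)x-sy\|$ is small whenever $s\in\Sigma$ and $s2^{-\ell_k}$ is small. Since $A_N\phi(y)\to\alpha_M$, the mean of $\int\phi\,d\mu_p$ over each marked simplex is $\alpha_M$.

A maximal null simplex of $\Omega_1$ has size at least the total size of the marked simplices it contains. Since their levels are separated, equality holds only if it is itself marked. By Theorem \ref{structure}(1), the maximal null simplices are therefore exactly the marked ones. Now \eqref{average} and Theorem \ref{structure}(3) give \eqref{profile} along our subsequence. Every sequence tending to infinity has such a subsequence, so \eqref{profile} holds.
\end{proof}

For part (2) we may assume that $\beta<1$. For large $k$ take $t_k=(1-\beta^{1/r})k!$ and $\ell_k=\beta^{1/r}k!$. Then $\limsup a(T)/T^r=\beta$ and $\limsup\sigma(T)/T=\beta^{1/r}$. By Lemma \ref{construction}, $\dim_H\overline J(\alpha)\geq1-\beta^{1/r}$.

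For part (3) let $\beta=\Psi(d)$. Let $\xi$ attain the maximum in the definition of $R(d)$, and put
\[\theta=1+\xi,\qquad t_k=(1+d\xi)\theta^k,\qquad\ell_k=(1-d)\xi\theta^k.\]
Thus $t_k+\ell_k=\theta^{k+1}$. To compute limits we may let $k$ range over $\Z$, which changes $\sigma$ and $a$ by bounded amounts. Then $\sigma(T)/T$ and $a(T)/T^r$ are invariant under $T\mapsto\theta T$. The first has maximum $1-d$, attained at $T=\theta^k$. For the second, note that
\[a(\theta^k)=a(t_k)=(1-d)^rg(\xi)\theta^{kr}=R(d)t_k^r.\]
The function $a(T)/T^r$ decreases on $[\theta^k,t_k]$. At $T=t_k+z\leq\theta^{k+1}$ it equals $(a(t_k)+z^r)/(t_k+z)^r$. It has the same value at $\theta^k$ and at $\theta^{k+1}$, so the minimum in \eqref{calculus} is reached in this range. Hence $\liminf a(T)/T^r=\Phi(R(d))=\beta$. By Lemma \ref{construction}, $\dim_H\underline J(\alpha)\geq d$. This completes the proof of Theorem \ref{main}.

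\begin{rem}
Coprimality is used in Lemma \ref{elementary}(2) and Proposition \ref{sparse}. We do not treat generators which are only multiplicatively independent. The proof gives no rates, since Theorem \ref{evertse} is ineffective.
\end{rem}

\section{Examples}\label{examples}
For $r=2$ the lower spectrum is an explicit algebraic function. Here $g(\xi)=\xi/(\xi+2)$ and $\Phi(y)=y/(1+y)$. The maximum defining $R(d)$ is attained when $d\xi(\xi+1)=1$. Substituting $\theta=1+\xi$ gives the following description of the exponential sums along Furstenberg's sequence.

\begin{coro}
Let $\Sigma=\{2^i3^j\}$ and $\phi(x)=\cos2\pi x$. For $0<\alpha\leq1$,
\[\dim_HJ(\alpha)=0,\qquad\dim_H\overline J(\alpha)=1-\sqrt\alpha.\]
We have $\dim_H\underline J(\alpha)=0$ for $\alpha\geq1/2$. For $0<\alpha<1/2$,
\[\dim_H\underline J(\alpha)=\frac1{\theta(\theta-1)},\qquad\text{where}\quad\alpha=\frac{(\theta^2-\theta-1)^2}{\theta^2(2\theta^2-1)},\quad\theta>\frac{1+\sqrt5}2.\]
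\end{coro}

For instance, $\overline J(1/4)$ and $\underline J(1/28)$ both have dimension $1/2$.

Usuki \cite{us} bounded the dimension of the set of points whose orbit has only a small uniformly distributed portion. For the averages considered here we obtain the exact value.

\begin{coro}
Let $0<c<1$. The set of $x$ for which some limit point $\mu$ of $\frac1N\sum_{n\leq N}\delta_{s_nx}$ fails to satisfy $\mu\geq c\lambda$ has Hausdorff dimension $1-(1-c)^{1/r}$.
\end{coro}

\begin{proof}
For such $x$, along some admissible sequence $\mathcal N$ fills a proportion greater than $1-c$ of $\Omega_1$. The upper bound follows as for $\overline J(\alpha)$. For the lower bound, the set contains $\overline J(\beta)$ for $\phi(x)=\cos2\pi x$ and every $\beta>1-c$.
\end{proof}

We end with two applications of Theorem \ref{equi}.

\begin{eje}
Fix any integer base and a set $E\subset\N$ whose density exists and is less than $1$. Prescribe the digits of $x$ in the positions of $E$ arbitrarily, and choose the others independently and uniformly. The law of $x$ is exact dimensional with positive dimension, so $(s_nx)$ is almost surely uniformly distributed. The blocks of prescribed digits may have unbounded length.
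\end{eje}

\begin{eje}
An ergodic measure for the Gauss map with positive entropy and finite Lyapunov exponent is exact dimensional, with positive dimension. Let $\alpha\in(1,\infty)$, and consider the numbers whose continued fraction digits have arithmetic mean $\alpha$. By \cite{ij}, the dimension of this set is the supremum of the dimensions of the measures of this kind which it carries. So the dimension is unchanged if we also require $(s_nx)$ to be uniformly distributed. By Theorem \ref{main}, it drops to zero if we require $(s_nx)$ to have any other limiting distribution.
\end{eje}

\end{document}
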